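\documentclass[11pt,reqno]{amsproc}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\usepackage{times,amsmath,amssymb,amsthm,geometry}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\ud}{\mathrm d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\ip}[2]{\langle\!\langle #1,#2\rangle\!\rangle}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Weak-noise limit of the Toda lattice]{Weak-noise conductivity and completeness of conserved charges for the Toda lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
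\subjclass[2020]{82C70, 37K60, 60H10, 82B44}
\keywords{Toda lattice, Green--Kubo formula, averaging principle, weak integrability breaking, Anderson localization}

\begin{abstract}
We determine the weak-noise asymptotics of the Green--Kubo conductivity of the Toda lattice coupled to Langevin reservoirs of strength $\gamma$ at every site. At every temperature and pressure the conductivity is asymptotic to $\kappa_0/\gamma$, where $\kappa_0$ is the squared norm of an orthogonal projection defined by the random Lax matrix. The limits of weak noise and large volume may be taken in any order. The obstacle is that an infinite integrable system might have conserved quantities other than the known ones. We exclude this in the Sobolev class selected by the noise: the momentum gradient of an extensive conserved quantity, if square integrable, is the diagonal of a deterministic function of the Lax matrix. The proof combines a master symmetry, Anderson localization, and the ergodicity of a flow that moves a single eigenvector.
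\end{abstract}

\maketitle

\section{Introduction}

Oscillator chains with a stochastic perturbation are a standard testing ground for the theory of heat conduction. In the model of self-consistent reservoirs \cite{BRV,BLL,BLLO}, each particle is coupled to its own Langevin bath, and the conductivity is expressed through equilibrium correlations. If the chain is integrable, the noise is the only mechanism that relaxes the conserved part of the current. The physics literature describes this regime by a kinetic equation for the conserved charges \cite{BDV,LLR}. That description rests on the hypothesis that the known charges are complete.

We consider the Toda chain on the ring $\Z/N\Z$, with stretches $r_x$, momenta $b_x$, and $a_x=e^{-r_x/2}$:
\begin{equation}\label{eq:model}
\ud r_x=(b_{x+1}-b_x)\,\ud t,\qquad
\ud b_x=(a_{x-1}^2-a_x^2)\,\ud t-\gamma b_x\,\ud t+\sqrt{2\gamma}\,\ud B_x .
\end{equation}
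Here the $B_x$ are independent Brownian motions. The process starts from the Gibbs measure with temperature $1$ and pressure $\theta>0$. The total heat current and the regularized Green--Kubo conductivity are
\begin{equation}\label{eq:GK}
J=\frac12\sum_x(a_x^2-\theta)(b_x+b_{x+1}),\qquad
\kappa_{N,\nu}(\gamma)=\frac1N\int_0^\infty e^{-\nu t}\,\E[J(t)J(0)]\,\ud t .
\end{equation}
Our goal is to find the limit of $\gamma\kappa_{N,\nu}(\gamma)$ as $\gamma\to0$ in the thermodynamic limit.

For harmonic chains the conductivity is explicit \cite{BLL}. For anharmonic potentials of quadratic growth, Bonetto, Lebowitz, Lukkarinen and Olla \cite{BLLO} proved that the Green--Kubo integral converges and is at most $C/\gamma$. For the Toda chain, the conserved quantities give lower bounds, both without noise \cite{Zot} and with velocity flips \cite{BO}; see \cite{ILOS} for simulations with conservative noise. Bounds of this kind cannot identify the limit, since any further conserved quantity could increase it. For the deterministic chain, Aggarwal \cite{Agg,Agg2} and Aggarwal and Nicoletti \cite{AN1,AN2} have recently established the quasiparticle picture, fluctuation results and a hydrodynamic limit predicted by generalized hydrodynamics \cite{Spo}. These works describe the Lax charges and their currents. To our knowledge, neither a classification of the conserved quantities in thermal equilibrium nor the weak-noise limit has been obtained.

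For finitely many degrees of freedom, such limits follow from the averaging principle \cite{FW,HP,Kur}: the Dirichlet form of the noise is restricted to the first integrals of finite energy. Three difficulties arise in infinite volume. First, a first integral is only a functional on local observables, and there are no invariant tori on which to invoke non-resonance. Second, the Lax matrix has dense point spectrum, so the coefficient attached to one eigenvalue could depend on all the others. Third, the norm supplied by the noise does not obviously control the spectral function, which is needed for approximation by local charges.

We resolve the first difficulty with the master symmetry of the Toda hierarchy \cite{Dam}. It shows that a quantity conserved by the Toda flow is conserved by every higher flow, in the spirit of the boost test for spin chains \cite{GM}. Localization then turns its gradient into the diagonal of a random matrix that commutes with the Lax matrix. As in \cite{Agg}, we regard localized eigenvectors as quasiparticles. Moving one of them by the double commutation flow \cite{GT} removes the second difficulty, because this flow is ergodic. Conserved quantities of the same flow remove the third.

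The outcome is a completeness theorem (Theorem \ref{thm:complete}), an averaging principle (Theorem \ref{thm:average}), and the asymptotics of the conductivity (Corollary \ref{cor:kappa}). Completeness is proved only for charges with a square integrable momentum gradient. This is what Langevin reservoirs require, but it does not cover velocity flips.

Section \ref{S:Pre} fixes the setting, and section \ref{S:MR} states the theorems. Section \ref{S:TC} applies them to the heat current. The proofs are in section \ref{S:Pf}, except for two preliminary lemmas proved in Appendix \ref{S:App}.

\section{Preliminaries}\label{S:Pre}

Let $\mu$ be the law of the configuration $\omega=(a_x,b_x)_{x\in\Z}$ under which all variables are independent, $b_x$ is standard Gaussian, and $a_x^2$ is Gamma distributed with shape $\theta$ and rate $1$. We write $\E$ for its expectation, $\|\cdot\|_p$ for the norm of $L^p(\mu)$, and $\br{x}=2+|x|$. The shifts $\tau_x$ act on functions by $\tau_xb_0=b_x$ and $\tau_xa_0=a_x$. The terms even and odd refer to the map $b\mapsto-b$. We set
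\[
\partial_x=\partial_{b_x},\qquad D_x=\partial_{r_x}-\partial_{r_{x-1}},
\]
and a star denotes the formal adjoint in $L^2(\mu)$, so that $\partial_x^*=b_x-\partial_x$.

\subsection{Extensive observables and charges}

Let $\cC$ be the space of functions of finitely many $(a_x,b_x)\in[0,\infty)\times\R$ that are smooth, with all derivatives of polynomial growth. Define
\[
\ip{f}{g}=\sum_{x\in\Z}\operatorname{Cov}(\tau_xf,g),\qquad \|g\|_\cH^2=\ip gg,
\]
and let $\cH$ be the associated Hilbert space. If $g$ depends on $\ell$ consecutive sites, then
\begin{equation}\label{eq:range}
\|g\|_\cH\le\sqrt{2\ell}\,\|g\|_2 .
\end{equation}
Let $A$ be the vector field of \eqref{eq:model} with $\gamma=0$, on $\Z$.

\begin{definition}
A \emph{charge} is a linear functional $F$ on $\cC$, bounded with respect to $\|\cdot\|_\cH$, such that $F(Ag)=0$ for all $g\in\cC$. It has \emph{gradient} $\xi\in L^2(\mu)$ if $F(\partial_0^*g)=\E[\xi g]$ for all $g\in\cC$. It is \emph{odd} if it vanishes on even functions.
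\end{definition}

We identify charges with elements of $\cH$; compare the pseudolocal charges of \cite{Doy}. Boundedness implies that $F$ is shift invariant and vanishes on constants.

\subsection{The Toda hierarchy}

The Lax matrix $L$ is the symmetric tridiagonal matrix with $L_{xx}=b_x$ and $L_{x,x+1}=a_x$ \cite{Fla}. For a matrix $Y$, let $RY$ be one half of its strictly upper triangular part minus one half of its strictly lower triangular part. For a polynomial $\varphi$, the equation $\dot L=[L,R\varphi(L)]$ defines the vector field $A_\varphi$, with
\begin{equation}\label{eq:Aphi}
\begin{split}
A_\varphi a_x&=\tfrac12a_x\big(\varphi(L)_{xx}-\varphi(L)_{x+1,x+1}\big),\\
A_\varphi b_x&=a_{x-1}\varphi(L)_{x-1,x}-a_x\varphi(L)_{x,x+1}.
\end{split}
\end{equation}
We write $A_n$ for $\varphi=\lambda^n$, so that $A_1=A$. These fields commute and satisfy $A_\varphi^*=-A_\varphi$. Put
\[
q_\varphi=\hat\varphi(L)_{00},\quad \hat\varphi(\lambda)=\int_0^\lambda\varphi,\qquad
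H_h=\sum_y\big((D_yh)\partial_y-(\partial_yh)D_y\big).
\]
Then $A_\varphi=H_h$ for the formal sum $h=\sum_x\tau_xq_\varphi$. This sum has $\partial_xh=\varphi(L)_{xx}$ and $D_xh=A_\varphi b_x$. In particular, $q_\varphi$ is a charge with gradient $\varphi(L)_{00}$.

The master symmetry $X$ \cite{Dam} is given by
\[
Xa_x=a_x\big((1-x)b_x+(1+x)b_{x+1}\big),\qquad
Xb_x=b_x^2+(1+2x)a_x^2+(3-2x)a_{x-1}^2 .
\]
For $g\in\cC$ it satisfies
\begin{gather}
X\tau_yg=\tau_yXg-2y\,\tau_yAg,\qquad [X,A_\varphi]=A_{\lambda^2\varphi'},\label{eq:X1}\\
\E[Xg]=-\sum_x\E[g\,\tau_xd],\qquad d=b_0\big(2+2\theta-b_0^2-3a_0^2-3a_{-1}^2\big).\label{eq:X2}
\end{gather}
The first identity is immediate, and \eqref{eq:X2} is an integration by parts. For the commutator, consider an open chain on $\{0,\dots,m\}$, with eigenvalues $\lambda_i$ and unit eigenvectors $\psi_i$. There $XL=L^2+[L,B]$, where $B$ is antisymmetric and tridiagonal with $B_{x,x+1}=-xa_x$. Hence $X\lambda_i=\lambda_i^2$ and $X\psi_i(0)=0$. Also $A_\varphi\lambda_i=0$ and $A_\varphi\log\psi_i(0)^2=\varphi(L)_{00}-\varphi(\lambda_i)$. The commutator formula follows in these coordinates. It is local, and it extends to $\Z$ by the first identity in \eqref{eq:X1}.

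A matrix $Y$ is called \emph{short} if there is $c>0$ such that $|Y_{xy}|\le C_\varepsilon e^{\varepsilon|x|-c|x-y|}$ for every $\varepsilon>0$. Short matrices form an algebra that is closed under transposition and under $R$. They map exponentially decaying vectors to exponentially decaying vectors.

We approximate the flows by flows on rings. Fix a smooth function $\chi$ that equals $1$ on $[-1,1]$ and vanishes outside $[-2,2]$. Let $\Phi^\varphi_{N}$ be the time-one map of $A_\varphi$ on the ring with sites $-N,\dots,N$. For $g\in\cC$ and large $N$, put
\[
g_N^\varphi=\chi_N\cdot g\circ\Phi_N^\varphi\in\cC,\qquad
\chi_N=\prod_{|x|\le N}\chi\Big(\frac{a_x}{\log N}\Big)\chi\Big(\frac{b_x}{\log N}\Big).
\]
Since the flows commute,
\begin{equation}\label{eq:exact}
\partial_t\,g_N^{\varphi+t\tilde\varphi}=(A_{\tilde\varphi}g)_N^{\varphi+t\tilde\varphi}.
\end{equation}
We write $u\approx u'$ if $\|u-u'\|_p=O(N^{-K})$ for all finite $p$ and $K$.

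\begin{lemma}\label{lem:flow}
Let $\varphi,\tilde\varphi$ be polynomials of degree at most $n$, and let $g\in\cC$.

(i) The field $A_\varphi$ generates a flow $\Phi_t^\varphi$ that preserves $\mu$ and commutes with the shifts. Along almost every orbit, and locally uniformly in $t$, the entries at site $x$ are $O(\log\br x)$ and
\[
L(t)=U(t)L(0)U(t)^T,\qquad \dot U=-(R\varphi(L))U,\qquad U(0)=I,
\]
where $U(t)$ is orthogonal and short.

(ii) Uniformly over $\varphi,\tilde\varphi$ with coefficients at most $2N^{9/10}$ in modulus,
\[
g_N^\varphi\approx g\circ\Phi_1^\varphi,\qquad
A_{\tilde\varphi}^kg_N^\varphi\approx(A_{\tilde\varphi}^kg)_N^\varphi\ \ (k=1,2),\qquad
Xg_N^\varphi\approx(Xg+A_{\lambda^2\varphi'}g)_N^\varphi .
\]

(iii) If $u,u'\in L^{4/3}(\mu)$ and $\E[uA_\varphi g]=-\E[u'g]$ for all $g\in\cC$, then $u\circ\Phi_t^\varphi-u=\int_0^tu'\circ\Phi_{t'}^\varphi\,\ud t'$.
\end{lemma}

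\subsection{Localization}

Let $\sigma$ be the spectral measure of $L$ at site $0$, and let $\rho=\E\sigma$ be the density of states. Thus $\varphi(L)_{00}=\int\varphi\,\ud\sigma$. Since $\E(L^{2k})_{00}\le(Ck)^k$, the measure $\rho$ has all exponential moments, and polynomials are dense in $L^2(\rho)$. We use spectral averaging \cite{SW,AW} in the form
\begin{equation}\label{eq:specav}
\E[\sigma(\ud\lambda)\mid\text{all entries except }b_0]\le\ud\lambda .
\end{equation}

We also use two estimates for the restriction $L_I$ of $L$ to a finite interval $I$. They are \cite[Lemmas 3.16 and 3.18]{Agg}, and the first goes back to \cite{ASFH,Sch}. With constants depending only on $\theta$,
\begin{gather}
\sup_{\lambda\in\R}\E\big|(L_I-\lambda)^{-1}_{xy}\big|^{1/2}\le Ce^{-c|x-y|},\label{eq:FM}\\
\mu\big(L_I\text{ has two eigenvalues at distance less than }\delta\big)\le C\big(\delta|I|^3+e^{-c|I|^2}\big).\label{eq:sep}
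\end{gather}

\begin{lemma}\label{lem:loc}
(i) For almost every $\lambda$, the equation $L\psi=\lambda\psi$ almost surely has a solution $\psi^+$ that is square summable at $+\infty$. It is unique up to a factor, it has no zeros, and
\begin{equation}\label{eq:tail}
\E\big|\psi^+(y)/\psi^+(x)\big|^{1/4}\le C(1+|\lambda|)^{-1/4}e^{-c(y-x)},\qquad y>x .
\end{equation}

(ii) Almost surely $L$ has simple pure point spectrum, and its real unit eigenvectors $\psi_\lambda$ have no zeros. For $t\ge0$ and $p<\infty$, there are $C,c>0$ such that
\[
\cQ_t(x,y):=\sum_\lambda e^{t|\lambda|}|\psi_\lambda(x)\psi_\lambda(y)|
\quad\text{satisfies}\quad \|\cQ_t(x,y)\|_p\le Ce^{-c|x-y|}.
\]

(iii) Let $x_\lambda$ maximize $|\psi_\lambda|$. Almost surely, with a random constant $C$, at most $C\br x^2$ eigenvalues have $x_\lambda=x$, and for $\lambda\ne\lambda'$,
\[
|\psi_\lambda(x)|\le C\br{x_\lambda}^3e^{-c|x-x_\lambda|},\qquad
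|\lambda-\lambda'|^{-1}\le C(\br{x_\lambda}+\br{x_{\lambda'}})^7 .
\]
\end{lemma}

Here and below, $\sum_\lambda$ runs over the eigenvalues of $L$. On pairs $(\omega,\lambda)$ we use the $\sigma$-finite measure $\E\sum_\lambda$ and the probability measure $\hat\E[Y]=\E\sum_\lambda\psi_\lambda(0)^2Y$. Under $\hat\E$, the configuration has law $\mu$ and the eigenvalue has law $\rho$. Since $\sum_x\psi_\lambda(x)^2=1$, shift invariance gives
\begin{equation}\label{eq:MT}
\E\sum_\lambda Y=\hat\E\sum_x\tau_xY .
\end{equation}

\section{Main results}\label{S:MR}

Let $\cS$ be the closure in $L^2(\mu)$ of the span of the variables $(L^k)_{00}$, $k\ge0$. By Jensen's inequality, $\|\varphi(L)_{00}\|_2\le\|\varphi\|_{L^2(\rho)}$. Hence $\cS$ contains $\varphi(L)_{00}$ for every $\varphi\in L^2(\rho)$. Our first result says that these are all the gradients of charges.

\begin{theorem}\label{thm:complete}
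Let $\theta>0$, and let $F$ be a charge with gradient $\xi\in L^2(\mu)$. Then there is a deterministic function $\varphi_*\in L^2(\rho)$ such that $\xi=\varphi_*(L)_{00}$ almost surely. If $F$ is odd, there are even polynomials $\varphi_k$ such that $q_{\varphi_k}\to F$ in $\cH$ and $\varphi_k(L)_{00}\to\xi$ in $L^2(\mu)$.
\end{theorem}

The generator of \eqref{eq:model} is $\cL=A-\gamma\sum_x\partial_x^*\partial_x$, and the product measure on the ring is invariant. For an even function $v\in\cC$, consider the odd extensive observable
\[
J_v=\sum_{x\in\Z/N\Z}\partial_x^*\tau_xv .
\]
Our second result gives the Laplace transform of its correlation function on the time scale $1/\gamma$.

\begin{theorem}\label{thm:average}
Let $\theta>0$, and let $v\in\cC$ be even. Suppose that $\gamma\to0$, $N\to\infty$ and $\nu/\gamma\to s\in[0,\infty)$, with $\gamma,\nu>0$. Then
\begin{equation}\label{eq:limit}
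\frac\gamma N\,\E\big[J_v(\nu-\cL)^{-1}J_v\big]\longrightarrow
\sup_\varphi\Big\{2\E[v\,\varphi(L)_{00}]-\|\varphi(L)_{00}\|_2^2-s\|q_\varphi\|_\cH^2\Big\},
\end{equation}
where $\varphi$ ranges over even polynomials. For $s=0$ the limit is $\|\Pi_\cS v\|_2^2$, where $\Pi_\cS$ is the orthogonal projection onto $\cS$.
\end{theorem}

The right-hand side of \eqref{eq:limit} is the resolvent form obtained by restricting the Dirichlet form of the noise to the Lax charges. This is the linearized kinetic description of \cite{BDV,LLR}, in the odd sector. No relation between $N$ and $\gamma$ is assumed.

\section{Thermal conductivity}\label{S:TC}

The heat current in \eqref{eq:GK} equals $J_v$ with $v=\frac12(a_{-1}^2+a_0^2)-\theta$.

\begin{corollary}\label{cor:kappa}
For every $\theta>0$,
\[
\gamma\,\kappa_{N,\nu}(\gamma)\longrightarrow\kappa_0(\theta):=\frac\theta2-\frac14\operatorname{dist}_{L^2(\mu)}(b_0^2,\cS)^2
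\]
as $\gamma\to0$, $N\to\infty$ and $\nu/\gamma\to0$. Moreover,
\[
\frac{\theta^2}{2(1+\theta)}\le\kappa_0(\theta)<\frac\theta2 .
\]
In particular, if $\kappa(\gamma)$ is any limit point of $\kappa_{N,\nu}(\gamma)$ as $N\to\infty$ and $\nu\to0$, then $\kappa(\gamma)\sim\kappa_0(\theta)/\gamma$ as $\gamma\to0$.
\end{corollary}

\begin{proof}
We have $\|v\|_2^2=\theta/2$ and $2v=(L^2)_{00}-2\theta-b_0^2$. So the limit follows from Theorem \ref{thm:average}. The variable $(L^2)_{00}$ has variance $2+2\theta$ and covariance $\theta$ with $v$, which gives the lower bound.

Every element of $\cS$ satisfies the weak equation \eqref{eq:wave} below, because the gradients $\varphi(L)_{00}$ do and the equation is closed in $L^2(\mu)$. The polynomial $\xi=b_0^2$ does not satisfy it: at $b\equiv0$ we have $A^2\xi=2(a_{-1}^2-a_0^2)^2$, while $\xi''_0=0$. Hence $b_0^2\notin\cS$.
\end{proof}

The constant is determined by static moments. It is the increasing limit, as $n\to\infty$, of $y^TG^{-1}y$, where $G_{kl}=\E[(L^{2k})_{00}(L^{2l})_{00}]$ and $y_k=\E[v(L^{2k})_{00}]$ for $0\le k,l\le n$. These entries are polynomials in $\theta$.

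At inverse temperature $\beta$ and pressure $P$, the Green--Kubo integral carries the prefactor $\beta^2$. Multiplying $a$ and $b$ by $\sqrt\beta$ and dividing time by $\sqrt\beta$ reduces to temperature $1$. The conductivity is therefore asymptotic to $\kappa_0(\beta P)/(\beta\gamma)$.

\section{Proof of main results}\label{S:Pf}

Until the end of subsection \ref{S:Pf1}, $F$ is a charge with gradient $\xi$, and $\xi_x=\tau_x\xi$.

\subsection{Invariance under the hierarchy}

The first lemma does not use the gradient.

\begin{lemma}\label{lem:hier}
For every polynomial $\varphi$ and every $g\in\cC$, we have $F(A_\varphi g)=0$.
\end{lemma}

\begin{proof}
We argue by induction, noting that $A_0=0$. Suppose that $F$ vanishes on $A_1\cC$ and on $A_n\cC$. Let
\[
\varphi=T\lambda^n+t\lambda,\qquad T=N^{9/10},\qquad 0\le t\le N^{3/4}.
\]
For fixed $u\in\cC$, Lemma \ref{lem:flow} and \eqref{eq:range} give, uniformly in $t$,
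\begin{equation}\label{eq:iso}
\|u_N^\varphi\|_\cH=\|u\|_\cH+o(1),\qquad F(u_N^\varphi)=F(u)+o(1).
\end{equation}
Indeed, only $O(N)$ covariances contribute to $\|u_N^\varphi\|_\cH^2$, and each differs from the corresponding covariance of $u$ by $O(N^{-K})$. For the second claim, \eqref{eq:exact} gives $\partial_{t'}u_N^{t'\varphi}\approx A_\varphi u_N^{t'\varphi}$ for $0\le t'\le1$, and $F$ vanishes on the right-hand side.

Fix $\varepsilon>0$, and choose a centered $f\in\cC$ with $\|F-f\|_\cH\le\varepsilon$. Let $h_t=g_N^\varphi-\E g_N^\varphi$. By Lemma \ref{lem:flow}(ii) and \eqref{eq:iso},
\begin{align}\notag
\ip f{Xh_t}&=nT\ip f{(A_{n+1}g)_N^\varphi}+O(N^{3/4})\\
&=nT\big(F(A_{n+1}g)+\mathcal E_t\big),\qquad |\mathcal E_t|\le\varepsilon\|A_{n+1}g\|_\cH+o(1).\label{eq:boost1}
\end{align}

On the other hand, we apply \eqref{eq:X2} to $h_t\tau_yf$, sum over $y$, and use \eqref{eq:X1}. Since $h_t$, $f$ and $d$ are centered, all sums are finite, and
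\begin{equation}\label{eq:boost2}
\ip f{Xh_t}=-\ip{h_t}{Xf}-2\sum_yy\,\E[(Ah_t)\tau_yf]-\ip{h_t}{\textstyle\sum_{|z|\le3N}f\,\tau_zd}.
\end{equation}
The first term is $O(1)$ by \eqref{eq:iso}. The third is $O(\sqrt N)$, because $\ip{f\tau_zd}{f\tau_{z'}d}$ is bounded and vanishes unless $|z|-|z'|$ is bounded. In the second term, $Ah_t\approx\partial_th_t$, and
\[
\Big|\sum_yy\,\E[h_t\tau_yf]\Big|\le\|h_t\|_2\Big\|\sum_{|y|\le2N}y\,\tau_yf\Big\|_2=O(N^{3/2}).
\]
So the average of \eqref{eq:boost2} over $t\in[0,N^{3/4}]$ is $O(N^{3/4})=o(T)$. Comparison with \eqref{eq:boost1} yields $|F(A_{n+1}g)|\le\varepsilon\|A_{n+1}g\|_\cH$. Since $\varepsilon$ is arbitrary, the induction is complete.
\end{proof}

Next we construct the Hamiltonian vector field of $F$.

\begin{lemma}\label{lem:jacobi}
There is $\pi\in L^{3/2}(\mu)$ with the following property. Let $\pi_x=\tau_x\pi$ and $M=\sum_y(\pi_y\partial_y-\xi_yD_y)$. For every polynomial $\varphi$, along the flow $\Phi_t^\varphi$ and in the sense of Lemma \ref{lem:flow}(iii),
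\begin{equation}\label{eq:lin}
\dot\xi_x=M\big(\varphi(L)_{xx}\big),\qquad \dot\pi_x=M(A_\varphi b_x).
\end{equation}
\end{lemma}

\begin{proof}
Let $V$ be $\partial_x$ or $D_x$. Then $A_\varphi V^*=V^*A_\varphi-[V,A_\varphi]^*$. Moreover, $[V,A_\varphi]=H_h$, with $h=\varphi(L)_{xx}$ or $h=A_\varphi b_x$, respectively. By Lemma \ref{lem:hier},
\begin{equation}\label{eq:comm}
F(V^*A_\varphi g)=F(H_h^*g).
\end{equation}
Take $\varphi=\lambda$. The choice $V=\partial_x$ gives $F(D_x^*g)=-\E[\xi_xAg]$. The choice $V=D_x$ then gives
\begin{equation}\label{eq:wave}
\E[\xi_xA^2g]=\E[\xi_x''g],\qquad
\xi''_x:=a_x^2(\xi_{x+1}-\xi_x)-a_{x-1}^2(\xi_x-\xi_{x-1})\in L^{3/2}(\mu).
\end{equation}
Let $k(t)=\E[\xi\,g_N^{t\lambda}]$. By \eqref{eq:exact}, \eqref{eq:wave} and Lemma \ref{lem:flow}(ii), both $|k|$ and $|k''|$ are at most $C\|g\|_3+o(1)$ on $[0,1]$. The same bound therefore holds for $k'(0)=\E[\xi Ag]+o(1)$. Hence there is $\pi\in L^{3/2}(\mu)$ with $F(D_x^*g)=\E[\pi_xg]$.

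It follows that $F(H_h^*g)=-\E[g\,Mh]$ for all $g,h\in\cC$. Now \eqref{eq:comm} is the weak form of \eqref{eq:lin}, and Lemma \ref{lem:flow}(iii) applies.
\end{proof}

\subsection{A matrix commuting with the Lax matrix}

We also write $M$ for the symmetric tridiagonal matrix obtained by applying the vector field $M$ to $L$:
\[
M_{xx}=\pi_x,\qquad M_{x,x+1}=\tfrac12a_x(\xi_x-\xi_{x+1}).
\]
Its entries are stationary and integrable, so they are almost surely $O(\br x)$.

By Lemma \ref{lem:flow}(i), the flows preserve the eigenvalues, and $A_\varphi\psi_\lambda=-(R\varphi(L))\psi_\lambda$. We use this formula and \eqref{eq:Aphi} to define $A_\varphi$ also when $\varphi$ is not a polynomial.

\begin{lemma}\label{lem:diag}
Almost surely, $\langle\psi_\lambda,M\psi_\lambda\rangle=0$ for every eigenvalue $\lambda$.
\end{lemma}

\begin{proof}
Let $g\in\cC$, and let $h$ be a bounded function on $\R$. The expectation of $\sum_\lambda h(\lambda)\xi_0g\psi_\lambda(0)^2$ is constant along each flow. By \eqref{eq:lin}, for every polynomial $\varphi$,
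\begin{equation}\label{eq:tag}
\E\sum_\lambda h(\lambda)\Big[\xi_0A_\varphi\big(g\psi_\lambda(0)^2\big)+g\psi_\lambda(0)^2M\big(\varphi(L)_{00}\big)\Big]=0 .
\end{equation}
In terms of the divided difference $\varphi[\lambda',\lambda'']$,
\[
M\big(\varphi(L)_{00}\big)=\sum_{\lambda',\lambda''}\varphi[\lambda',\lambda'']\,\psi_{\lambda'}(0)\psi_{\lambda''}(0)\langle\psi_{\lambda'},M\psi_{\lambda''}\rangle .
\]
If $|\varphi|+|\varphi'|\le Ce^{t|\cdot|}$, then
\begin{equation}\label{eq:dom}
|\varphi(L)_{xy}|\le C\cQ_t(x,y),\qquad
\big|M\big(\varphi(L)_{00}\big)\big|\le C\sum_{y,z}|M_{yz}|\cQ_t(0,y)\cQ_t(0,z).
\end{equation}
By Lemma \ref{lem:loc}(ii), these bounds justify \eqref{eq:tag} and the limits below.

Taylor expansion extends \eqref{eq:tag} to $\varphi=e^{it\cdot}$. We replace $h(\lambda)$ by $h(\lambda)e^{-it\lambda}$ and integrate in $t$ against a Fourier transform. This shows that \eqref{eq:tag} holds when, in the term indexed by $\lambda$, the function $\varphi$ is $k(\cdot-\lambda)$ for a given $k\in C_c^\infty(\R)$. We call this step \emph{centering}.

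Take $k(u)=u\chi(u/\eta)$, and let $\eta\to0$. Then $\sup|\varphi|\to0$, so the first term of \eqref{eq:tag} disappears. The divided differences stay bounded. They tend to $1$ if $\lambda'=\lambda''=\lambda$, and to $0$ otherwise. Hence
\[
\E\sum_\lambda h(\lambda)\,g\,\psi_\lambda(0)^4\langle\psi_\lambda,M\psi_\lambda\rangle=0 .
\]
Since $g$ and $h$ are arbitrary and $\psi_\lambda(0)\neq0$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:Xi}
Almost surely there is a symmetric short matrix $\Xi$ that commutes with $L$ and has diagonal $(\xi_x)$. Its eigenvalues, defined by $\Xi\psi_\lambda=m(\omega,\lambda)\psi_\lambda$, are invariant under the shifts and under every flow $\Phi_t^\varphi$.
\end{lemma}

\begin{proof}
Define
\[
K=\sum_{\lambda\neq\lambda'}\frac{\langle\psi_\lambda,M\psi_{\lambda'}\rangle}{\lambda-\lambda'}\,\psi_\lambda\psi_{\lambda'}^T .
\]
By Lemma \ref{lem:loc}(iii), the series converges entrywise and $|K_{xy}|\le C\br x^Ce^{-c|x-y|}$. The matrix $K$ is antisymmetric, and $[L,K]=M$ by Lemma \ref{lem:diag}. It is the only short matrix with these two properties. Indeed, a short matrix commuting with $L$ is diagonal in the eigenbasis, and so it vanishes if it is antisymmetric.

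Let $\Xi$ be the symmetric matrix with $R\Xi=K$ and $\Xi_{xx}=\xi_x$. Then $Y=R\Xi+\frac12\Xi$ is upper triangular, with diagonal $(\xi_x/2)$, and
\begin{equation}\label{eq:hess}
[L,Y]=[L,R\Xi]+\tfrac12[L,\Xi].
\end{equation}
The left-hand side vanishes below the subdiagonal, and its $(x+1,x)$ entry is $\frac12a_x(\xi_x-\xi_{x+1})$. So it agrees with $M=[L,R\Xi]$ below the diagonal. The antisymmetric matrix $[L,\Xi]$ is therefore zero. This defines $m$, which is shift invariant by construction.

To prove invariance under a flow, put
\[
\tilde\Xi(t)=U(t)\Xi U(t)^T,\qquad \tilde K=R\tilde\Xi,\qquad \tilde M=[L(t),\tilde K],\qquad B=R\varphi(L(t)).
\]
Let $\tilde\xi$ and $\tilde\pi$ be the diagonals of $\tilde\Xi$ and $\tilde M$. Since $\tilde\Xi$ commutes with $L(t)$, \eqref{eq:hess} shows that $\tilde M$ is tridiagonal, with $\tilde M_{x,x+1}=\frac12a_x(\tilde\xi_x-\tilde\xi_{x+1})$. The derivative of $\varphi(L)$ in the direction $\tilde M$ is $[\varphi(L),\tilde K]$.

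For symmetric $Y$ and $Z$, the diagonal of $[Y,RZ]$ is symmetric in $(Y,Z)$. As $\frac{\ud}{\ud t}\tilde\Xi=[\tilde\Xi,B]$, this gives the first equation in \eqref{eq:lin} for $\tilde\xi$. For the second we use the modified Yang--Baxter identity \cite{STS}
\[
[RY,RZ]-R\big([RY,Z]+[Y,RZ]\big)=-\tfrac14[Y,Z],
\]
which is checked on upper triangular, diagonal and lower triangular parts. Take $Y=\varphi(L)$ and $Z=\tilde\Xi$, which commute. Together with the Jacobi identity, this yields
\[
\frac{\ud}{\ud t}\tilde M=[[L,B],\tilde K]+[L,R[\tilde\Xi,B]]=[\tilde M,B]+[L,R[\varphi(L),\tilde K]].
\]
The last expression is the derivative of $[L,R\varphi(L)]$ in the direction $\tilde M$. Its diagonal gives the second equation in \eqref{eq:lin}.

Thus $(\tilde\xi,\tilde\pi)$ and $(\xi,\pi)\circ\Phi_t^\varphi$ solve the same linear system with the same initial value. The system has finite range and coefficients $O(\log^n\br x)$, for some $n$. Both solutions grow subexponentially in $x$ after integration over a bounded time interval. Iterating the integral equation $k$ times bounds their difference at $x$ by $C^{|x|+k}\log^{nk}(\br x+k)/k!$, which tends to $0$. So the solutions coincide. By uniqueness of $K$, we get $\Xi\circ\Phi_t^\varphi=U(t)\Xi U(t)^T$ almost surely. Since $\psi_\lambda$ evolves into $U(t)\psi_\lambda$, the number $m(\omega,\lambda)$ is preserved.
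\end{proof}

\subsection{Motion of a single eigenvector}

Fix a pair $(\omega,\lambda)$, write $\psi=\psi_\lambda$, and set
\[
w_x=\sum_{y\le x}\psi(y)^2,\quad \bar w_x=1-w_x,\quad u_x=\log\frac{w_x}{\bar w_x},\quad
\epsilon_x=\operatorname{sgn}\big(\psi(x)\psi(x+1)\big).
\]
The coordinates $\lambda$ and $(a_x,u_x,\epsilon_x)_{x\in\Z}$ determine $\psi$ up to sign. They also determine $b$, through the eigenvalue equation. We have
\begin{equation}\label{eq:w}
A_\varphi w_x=-\sum_{y\le x<z}\psi(y)\,\varphi(L)_{yz}\,\psi(z).
\end{equation}
If $\varphi$ is the indicator function of $\{\lambda\}$, then $\varphi(L)=\psi\psi^T$ and $\dot w_x=-w_x\bar w_x$. The resulting flow $\Theta_t$ is the double commutation flow \cite{GT}. It fixes $\lambda$ and the signs, and
\begin{equation}\label{eq:Theta}
u_x(t)=u_x-t,\qquad a_x(t)^2=a_x^2\,\frac{c_{x-1}c_{x+1}}{c_x^2},\qquad c_x=\bar w_x+w_xe^{-t}.
\end{equation}
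Differentiating the eigenvalue equation shows that $b(t)$ also obeys \eqref{eq:Aphi}. Hence $\dot L=[L,R(\psi\psi^T)]$, and every eigenvector $f$ evolves by $\dot f=-R(\psi\psi^T)f$.

Let $d_x=\log(\bar w_{x-1}/\bar w_x)>0$. Since $\psi$ is proportional to $\psi^+$, the variables $d_x$, $\epsilon_x$ and $\psi(y)/\psi(x)$, $y>x$, are functions of $\lambda$ and of the entries at sites $\ge x$. For almost every fixed $\lambda$, these functions form stationary ergodic sequences under $\mu$. By \eqref{eq:specav}, the $\hat\E$-law of $\lambda$ and the entries at sites $\ge1$ is absolutely continuous with respect to $\ud\lambda\otimes\mu$. So the ergodic theorem for these sequences, as $x\to+\infty$, holds $\hat\E$-almost surely. In particular,
\begin{equation}\label{eq:Gamma}
u_x/x\longrightarrow\Gamma(\lambda),\qquad 0<\Gamma(\lambda)\le C\log(2+|\lambda|),
\end{equation}
where $\Gamma(\lambda)$ is the $\mu$-mean of $d_x$. The upper bound holds because the eigenvalue equation gives
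\[
e^{d_x}=1+\frac{\psi(x)^2}{\bar w_x}\le1+\frac{(\lambda-b_{x+1})^2+a_{x+1}^2}{a_x^2}.
\]

\begin{lemma}\label{lem:erg}
The flow $\Theta_t$ preserves the measure $\E\sum_\lambda$. Moreover, there is a deterministic measurable function $\varphi_*$ such that, almost surely, $m(\omega,\lambda)=\varphi_*(\lambda)$ for every eigenvalue $\lambda$.
\end{lemma}

\begin{proof}
Let $\mathcal T$ consist of the smooth functions of $\lambda$, $(a_x,\epsilon_x)_{|x|\le n}$ and $(u_x)_{|x|\le n+1}$, $n\ge1$, with compact support in the set where the $a_x$ are positive and the $u_x$ are strictly increasing. This class determines measures, and it is invariant under $\Theta_t$ by \eqref{eq:Theta}. On the support of $G\in\mathcal T$, the values of $\psi$ that enter the signs stay away from $0$. So $G$ is smooth along the flows, and only boundedly many eigenvalues contribute to $\sum_\lambda G$.

Let $\zeta$ be a bounded measurable function of $(\lambda,m)$. By Lemma \ref{lem:Xi},
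\[
\E\sum_\lambda\zeta\,A_\varphi G=0
\]
for polynomial $\varphi$. By \eqref{eq:w} and \eqref{eq:dom}, centering applies as in Lemma \ref{lem:diag}. Take $k(u)=\chi(u/\eta)$, and let $\eta\to0$. Then $\varphi(L)_{yz}\to\psi(y)\psi(z)$, with the bound $C\cQ_0(y,z)$. So the identity holds for the generator of $\Theta_t$. Applying it to $G\circ\Theta_t$, we obtain
\begin{equation}\label{eq:inv}
\E\sum_\lambda\zeta\,G\circ\Theta_t=\E\sum_\lambda\zeta\,G .
\end{equation}
The choice $\zeta=1$ proves the first claim.

Let $\bar G=\sum_x\tau_xG$. This function is bounded, since on the support of $G$ the variable $u_0$ is bounded and $u_1-u_0$ is bounded below. The function $t\mapsto\tau_xG\circ\Theta_t$ vanishes unless $|t-u_x|\le C$. Hence
\[
\int_0^T\bar G\circ\Theta_t\,\ud t=\sum_{x:\,0\le u_x\le T}G_x+O(1),\qquad G_x:=\int_\R\tau_xG\circ\Theta_t\,\ud t .
\]
In $G_x$ we substitute $t=u_x+t'$ and write $c_z=\bar w_z(1+e^{u_z-t})$. By \eqref{eq:Theta}, the integral depends on $(u_z)$ only through the ratios $\bar w_z/\bar w_x$ and $w_z/w_x$. Thus $G_x$ is a fixed bounded continuous function of
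\[
\lambda,\qquad (a_z,\epsilon_z,d_z)_{|z-x|\le n+1},\qquad \bar w_x,
\]
and this function extends continuously to $\bar w_x=0$. Now $\bar w_x\to0$ as $x\to+\infty$. By the ergodic theorem and uniform continuity on compact sets, the averages of $G_x$ over $1\le x\le\ell$ converge to a function of $\lambda$ alone. Together with \eqref{eq:Gamma}, this shows that $T^{-1}\int_0^T\bar G\circ\Theta_t\,\ud t$ converges $\hat\E$-almost surely to some $G^*(\lambda)$.

By \eqref{eq:MT}, \eqref{eq:inv} and bounded convergence, $\E\sum_\lambda\zeta G=\hat\E[\zeta G^*(\lambda)]$. The right-hand side does not change when $\zeta$ is replaced by $\hat\E[\zeta\mid\lambda]$. Since $\mathcal T$ determines measures, $\zeta=\hat\E[\zeta\mid\lambda]$. Taking $\zeta=\arctan m$ completes the proof.
\end{proof}

We now know that
\begin{equation}\label{eq:xi}
\xi_x=\sum_\lambda\varphi_*(\lambda)\psi_\lambda(x)^2,\qquad
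Z_x:=\sum_\lambda|\varphi_*(\lambda)|\psi_\lambda(x)^2\le\Big(\sum_y\Xi_{xy}^2\Big)^{1/2}.
\end{equation}
In particular, $Z_x$ grows subexponentially. It remains to exclude cancellations between large terms in \eqref{eq:xi}.

\begin{lemma}\label{lem:L2}
The function $\varphi_*$ belongs to $L^2(\rho)$.
\end{lemma}

\begin{proof}
A subscript or argument $t$ indicates evolution by $\Theta_t$. By \eqref{eq:MT} and Lemma \ref{lem:erg},
\begin{equation}\label{eq:energy}
\hat\E\sum_x\psi_t(x)^2\xi_x(t)^2=\|\xi\|_2^2\qquad\text{for every }t.
\end{equation}
We bound the time average of the sum from below.

Let $f$ be an eigenvector orthogonal to $\psi$, and put $I_x=\sum_{y>x}\psi(y)f(y)$. Since $R(\psi\psi^T)$ is antisymmetric,
\[
\dot I_x=\frac12\sum_{z\le x<y}\psi(y)\psi(z)\big(\psi(z)f(y)+\psi(y)f(z)\big)=\frac12(w_x-\bar w_x)I_x .
\]
Therefore $e_x(f)=I_x/\sqrt{w_x\bar w_x}$ is conserved. As $\psi(x)f(x)=I_{x-1}-I_x$, we get $\psi_t(x)^2f_t(x)^2\le\frac12(e_{x-1}(f)^2+e_x(f)^2)$. By \eqref{eq:xi},
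\begin{equation}\label{eq:lower}
|\xi_x(t)|\ge|\varphi_*(\lambda)|\psi_t(x)^2-\frac{S_{x-1}+S_x}{2\psi_t(x)^2},\qquad
S_x:=\sum_{\lambda'\ne\lambda}|\varphi_*(\lambda')|\,e_x(\psi_{\lambda'})^2 .
\end{equation}
Minkowski's inequality and $\bar w_x\ge\psi(x+1)^2$ give
\begin{equation}\label{eq:S}
S_x^{1/2}\le w_x^{-1/2}\sum_{y>x}\Big|\frac{\psi(y)}{\psi(x+1)}\Big|\,Z_y^{1/2}.
\end{equation}

Call a site $x$ \emph{good} if
\[
\Big|\frac{\psi(y)}{\psi(z)}\Big|\le\frac{C_0e^{-c_0(y-z)}}{1+|\lambda|}\quad(z\in\{x,x+1\},\ y>z),
\qquad\sum_{y\ge x}e^{-c_0(y-x)}Z_y^{1/2}\le C_0 .
\]
By \eqref{eq:tail}, we can choose $c_0$ and $C_0$, independent of $\lambda$, so that each of the two conditions has $\mu$-probability at least $3/4$. The first depends only on $\lambda$ and the entries at sites $\ge x$, and the second only on $\omega$. By the ergodic theorem, the good sites have lower density at least $1/2$ at $+\infty$, $\hat\E$-almost surely.

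Let $x$ be good and so large that $w_{x-1}\ge1/2$. With constants independent of $(\omega,\lambda)$, \eqref{eq:S} gives $S_{x-1}+S_x\le C$. Moreover,
\[
u_x-u_{x-1}\ge d_x=\log\big(1+\psi(x)^2/\bar w_x\big)\ge c\log(2+|\lambda|).
\]
For $t\in[u_{x-1},u_x]$, it follows from \eqref{eq:Theta} that $\psi_t(x)^2=w_x(t)-w_{x-1}(t)\ge c$. Then \eqref{eq:lower} yields $|\xi_x(t)|\ge c|\varphi_*(\lambda)|-C$. By \eqref{eq:Gamma}, these time intervals have lower density at least $c$, uniformly in $\lambda$. Hence
\[
\liminf_{T\to\infty}\frac1T\int_0^T\sum_x\psi_t(x)^2\xi_x(t)^2\,\ud t\ge c\big(c|\varphi_*(\lambda)|-C\big)_+^2 .
\]
Fatou's lemma and \eqref{eq:energy} finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:complete}}\label{S:Pf1}

The first assertion is \eqref{eq:xi} together with Lemma \ref{lem:L2}. For the second, we claim that every odd charge $F'$ with gradient $\xi'$ satisfies
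\begin{equation}\label{eq:poinc}
\|F'\|_\cH\le\|\xi'\|_2 .
\end{equation}
Let $g$ be an odd polynomial in $(a,b)$. Its Hermite expansion in $b$ contains only degrees $\ge1$. So $g=\sum_x\partial_x^*\partial_xu$ for a polynomial $u$ with $\ip ug\le\ip gg$. Then
\[
F'(g)=\E\Big[\xi'\sum_x\tau_{-x}\partial_xu\Big],\qquad
\Big\|\sum_x\tau_{-x}\partial_xu\Big\|_2^2=\ip ug\le\|g\|_\cH^2 .
\]
Polynomials are dense in $\cH$, so \eqref{eq:poinc} follows.

If $F$ is odd, then $\xi$ is even. Since $\xi\in\cS$ and $(L^k)_{00}$ has parity $(-1)^k$, there are even polynomials $\varphi_k$ with $\varphi_k(L)_{00}\to\xi$. The charges $q_{\varphi_k}$ are odd, and \eqref{eq:poinc} applied to $F-q_{\varphi_k}$ gives $q_{\varphi_k}\to F$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:average}}

Let $W=\gamma(\nu-\cL)^{-1}J_v$. This function is centered and shift invariant, and the left-hand side of \eqref{eq:limit} equals $\E[v\,\partial_0W]$.

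On each set $\{\sum_xr_x=\mathrm{const}\}$, the operator $\cL$ is a Kramers--Fokker--Planck operator with smooth potential, plus an independent Ornstein--Uhlenbeck operator for the mean momentum. Smooth compactly supported functions form a core for such operators \cite[Proposition 5.5]{HN}. Consequently,
\[
\nu\|W\|_2^2+\gamma N\|\partial_0W\|_2^2\le\gamma N\,\E[v\,\partial_0W],
\]
and so
\begin{equation}\label{eq:apriori}
\|\partial_0W\|_2\le\|v\|_2,\qquad \nu\|W\|_2^2\le\gamma N\|v\|_2^2 .
\end{equation}
For $g\in\cC$ and large $N$, we also have
\begin{equation}\label{eq:weak}
\nu\E[Wg]+\E[WAg]+\gamma\sum_x\E[\partial_xW\,\partial_xg]=\gamma\E[J_vg].
\end{equation}

Let $W^-$ be the odd part of $W$. Then $\partial_0W^-$ is the even part of $\partial_0W$. The Gaussian Poincar\'e inequality in $b$ gives $\|W^-\|_2^2\le N\|v\|_2^2$. By shift invariance, for large $N$,
\[
|\E[W^-g]|=\frac1N\Big|\E\Big[W^-\sum_x\tau_xg\Big]\Big|\le\|v\|_2\|g\|_\cH .
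\]
Identify the ring with an interval centered at $0$. Along a subsequence, $\E[W^-g]\to F(g)$ for all $g\in\cC$, and $\partial_0W^-\rightharpoonup\xi$ in $L^2(\mu)$. The functional $F$ is bounded and odd, and it has gradient $\xi$.

We check that $F$ is a charge. If $g$ is odd, then $Ag$ is even and $F(Ag)=0$. If $g$ is even, then $\E[W^-Ag]=\E[WAg]$. By \eqref{eq:apriori} and shift invariance, the other terms of \eqref{eq:weak} are $O(\sqrt{\nu\gamma}+\gamma)$. So $F(Ag)=0$ in this case too.

Now take $g=q_\varphi$ in \eqref{eq:weak}, with $\varphi$ an even polynomial. The term $\E[WAq_\varphi]$ vanishes, because $W$ is shift invariant and $\sum_x\tau_xq_\varphi$ is conserved on the ring. Dividing by $\gamma$ and passing to the limit, we obtain
\begin{equation}\label{eq:euler}
s\ip F{q_\varphi}+\E[\xi\,\varphi(L)_{00}]=\E[v\,\varphi(L)_{00}].
\end{equation}
By Theorem \ref{thm:complete}, the pair $(F,\xi)$ lies in the closure of the pairs $(q_\varphi,\varphi(L)_{00})$ in $\cH\times L^2(\mu)$. Thus \eqref{eq:euler} says that $(F,\xi)$ maximizes the concave functional in \eqref{eq:limit} over this closure, and that the maximum is $\E[v\xi]$.

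Since $v$ is even, $\E[v\,\partial_0W]=\E[v\,\partial_0W^-]\to\E[v\xi]$. The limit does not depend on the subsequence, which proves \eqref{eq:limit}. For $s=0$, the supremum equals $\|\Pi_\cS v\|_2^2$, because $v$ is orthogonal to $(L^k)_{00}$ for odd $k$. \hfill$\square$

\appendix
\section{Proofs of lemmas}\label{S:App}

\subsection{Proof of Lemma \ref{lem:flow}}

The ring flows preserve the product measure and the norm of the periodic Lax matrix. On the support of $\chi_N$, this norm is at most $6\log N$. On the invariant set $\{\|L\|\le6\log N\}$, the field $A_\varphi$ has bounded range, and its first and second derivatives are bounded by
\[
\Lambda=CN^{9/10}\log^nN=o(N).
\]
Apply Gronwall's inequality to the variational equations, with the weight $e^{-\operatorname{dist}(x,y)}$. For $|t|\le1$, every first or second derivative of the $x$-th coordinate of $\Phi_N^{t\varphi}$ that involves site $y$ is at most $e^{C\Lambda-\operatorname{dist}(x,y)}$. Consequently, on this set,
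\begin{equation}\label{eq:cone}
\text{derivatives of }g\circ\Phi_N^{t\varphi}\text{ of order $1$ or $2$ involving a site }|y|\ge N/2\text{ are }O(e^{-N/3}).
\end{equation}

The same argument applies to the difference of two solutions. If all entries at sites $|x|\le N+1$ are at most $\log(N+1)$, then the flows on the rings with parameters $N$ and $N+1$ differ by $O(e^{-N/3})$ at sites $|x|\le N/2$. The exceptional event has probability $O(e^{-c\log^2N})$. Hence the ring flows converge almost surely, and the limit preserves $\mu$. Comparison with the ring of parameter $2|x|$ gives the bound $O(\log\br x)$. Solutions with this bound are unique, by the same estimate. This gives the group property and the commutation with shifts.

In the Dyson series for $U(t)_{xy}$, the term of order $k$ vanishes for $nk<|x-y|$, and it is at most $(C|t|\log^n(\br x+nk))^k/k!$. So $U(t)$ is short. Differentiation shows that $U^TU$, $UU^T$ and $U^TLU$ are constant, the second by uniqueness for the linear equation that it solves. This proves (i).

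Summing the differences between consecutive rings gives the first relation in (ii); the exceptional event is handled by H\"older's inequality. The fields $A_{\tilde\varphi}$ and $X$ differ from their ring versions only within a bounded distance of $\pm N$, and their coefficients are polynomially bounded. By \eqref{eq:cone}, these differences are negligible. Derivatives of $\chi_N$ are supported on an event of probability $O(e^{-c\log^2N})$, and they multiply polynomially bounded factors. The second relation therefore follows from the commutativity of the ring flows.

For the third, let $V$, $V'$ and $X_N$ be the ring versions of $A_\varphi$, $A_{\lambda^2\varphi'}$ and $X$. By \eqref{eq:X1}, $[X_N,V]=V'+V''$, where $V''$ acts only near $\pm N$. Differentiating $e^{(1-t)V}X_Ne^{tV}g$ in $t$ gives
\[
X_Ne^Vg=e^V(X_Ng+V'g)+\int_0^1e^{(1-t)V}V''e^{tV}g\,\ud t .
\]
The integral is negligible by \eqref{eq:cone}.

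For (iii), use \eqref{eq:exact} and (ii) to get $\partial_t\E[u\,g_N^{t\varphi}]=-\E[u'g_N^{t\varphi}]+o(1)$. Integrate in $t$, let $N\to\infty$, and use the invariance of $\mu$. \hfill$\square$

\subsection{Proof of Lemma \ref{lem:loc}}

The argument is the fractional moment method \cite{AW}, together with the estimates of \cite{DJLS}.

(i) By subharmonicity, \eqref{eq:FM} holds for complex energies. By Fatou's lemma, it holds for the boundary values $G(x,y)$ of the Green function on $[1,\infty)$, at almost every $\lambda$. Put $\psi^+(0)=1$ and $\psi^+(y)=-a_0G(1,y)$ for $y\ge1$, and extend $\psi^+$ to a solution on $\Z$. It decays exponentially at $+\infty$. It is unique up to a factor, because the Wronskian is constant. By stationarity, it has no zeros. The identity
\[
\lambda G(1,y)=b_1G(1,y)+a_1G(2,y)-\delta_{1y}
\]
and the Cauchy--Schwarz inequality give \eqref{eq:tail}.

(ii) The same statements hold at $-\infty$. By the Simon--Wolff argument \cite{SW}, based on \eqref{eq:specav}, the spectrum is simple and pure point, and each eigenvector is a nowhere vanishing multiple of $\psi^+$. For $y\ge1$, H\"older's inequality, \eqref{eq:specav} and \eqref{eq:tail} give
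\[
\E\sum_{|\lambda|\le y}|\psi_\lambda(0)\psi_\lambda(y)|
\le\Big(\E\sum_{|\lambda|\le y}\psi_\lambda(0)^2\Big|\frac{\psi_\lambda(y)}{\psi_\lambda(0)}\Big|^{1/4}\Big)^{4/7}\Big(\E\sum_\lambda\psi_\lambda(y)^2\Big)^{3/7}\le Ce^{-cy}.
\]
The eigenvalues with $|\lambda|>y$ contribute at most $\rho(|\lambda|>y)^{1/2}\le Ce^{-y}$. Since $\cQ_0\le1$, this proves the claim for $t=0$ and every $p$. For general $t$, use
\[
\cQ_t(x,y)\le\cQ_0(x,y)^{1/2}\big(\cQ_{2t}(x,x)\cQ_{2t}(y,y)\big)^{1/4}
\]
and the exponential moments of $\rho$.

(iii) By (ii), almost surely $\cQ_0(x,y)\le C\br x^2e^{-c|x-y|}$. Since $\psi_\lambda(x)^2\le\cQ_0(x_\lambda,x)$, half of the mass of $\psi_\lambda$ lies within distance $C\log\br{x_\lambda}$ of $x_\lambda$. Hence $|\psi_\lambda(x_\lambda)|\ge c/\br{x_\lambda}$. This gives the pointwise bound, and it gives the counting bound because $\sum_\lambda\psi_\lambda(x)^2=1$.

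By \eqref{eq:sep} and the Borel--Cantelli lemma, the eigenvalues of $L_{[-2n,2n]}$ are $n^{-6}$-separated for all large $n$. If $x_\lambda,x_{\lambda'}\in[-n,n]$, the restrictions of $\psi_\lambda$ and $\psi_{\lambda'}$ to $[-2n,2n]$ are orthonormal eigenvectors of this matrix up to errors $O(e^{-cn})$. So $|\lambda-\lambda'|\ge n^{-7}$ for large $n$. \hfill$\square$

\end{document}
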